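\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ee}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\allowdisplaybreaks
\title[Optimal angles of the functional calculus]
{Optimal Angles of the Functional Calculus for Classical and Quantum Markov Semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
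We prove that, for the generator of any symmetric contraction semigroup and any
$1<p<\infty$, the angle of the $H^\infty$-calculus on $L^p$ equals the angle of
sectoriality on $L^p$. The same holds for symmetric completely positive semigroups on
semifinite von Neumann algebras. As a consequence, the multiplier theorem of Carbonaro
and Dragi\v{c}evi\'c, with its optimal angle $\arcsin|1-2/p|$, extends to
noncommutative $L^p$ spaces, and its smoothness threshold drops from $3/2$ to $1/2$.
For non-symmetric semigroups on measure spaces, the angle of the calculus is at most
the larger of the angles of sectoriality on $L^p$ and on $L^2$. An explicit Markov
chain shows that the second angle cannot be omitted, so the angle of the calculus can
exceed that of sectoriality on $L^p$ itself. The proof applies a
Littlewood--Paley--Stein estimate, obtained from the pseudo-gradient of a non-local
Dirichlet form, to a weight.
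\end{abstract}
\maketitle

\section{Introduction}\label{section1}
Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. For
$1\le p<\infty$, we write $L^p$ for the complex space $L^p(\M,\tau)$, normed by
$$\|x\|_p=\tau(|x|^p)^{1/p},\qquad |x|=(x^*x)^{1/2},$$
and we put $L^\infty=\M$, $\langle x,y\rangle=\tau(xy^*)$ and $p'=p/(p-1)$; see
\cite{PX}. If $\M=L^\infty(M,\mu)$ and $\tau$ is integration against $\mu$, these are
the usual Lebesgue spaces. We call $x$ \emph{simple} if $|x|=\sum_{i=1}^na_ie_i$ with
$a_i>0$ and mutually orthogonal projections $e_i$ of finite trace. Simple elements are
dense in $L^p$ for $p<\infty$.

Consider a strongly continuous semigroup $P_t=e^{-tL}$ on $L^2$ such that
$$\|P_tx\|_p\le\|x\|_p,\qquad x\in L^1\cap L^\infty,\ 1\le p\le\infty,\ t\ge0.$$
It acts on every $L^p$ with $1<p<\infty$, and we keep the letter $L$ for the generator
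there. We work under one of the following two assumptions.
\begin{itemize}
\item[$(A1)$] $\M=L^\infty(M,\mu)$ for a $\sigma$-finite measure space $(M,\mu)$.
\item[$(A2)$] $L$ is self-adjoint on $L^2$, and $(P_t)_{t\ge0}$ extends to a
weak$^*$ continuous semigroup of normal completely positive contractions on $\M$.
\end{itemize}
Neither positivity nor symmetry is required in $(A1)$. If $(A1)$ holds and $L$ is
self-adjoint, $(P_t)_{t\ge0}$ is called a symmetric contraction semigroup. Assumption
$(A2)$ covers all trace-symmetric quantum Markov semigroups.

For $0<\theta<\pi$, let $\Sigma_\theta=\{\lambda\ne0:|\arg\lambda|<\theta\}$, and let
$H^\infty(\Sigma_\theta)$ be the algebra of bounded holomorphic functions on it. The
\emph{angle of sectoriality} $\omega_p$ is the infimum of those $\theta$ for which
$\lambda(\lambda-L)^{-1}$ exists and is uniformly bounded on $L^p$ for
$\lambda\notin\overline{\Sigma_\theta}$. If $\theta>\omega_p$ and
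$m\in H^\infty(\Sigma_\theta)$ decays like a power at $0$ and at $\infty$, then $m(L)$
is defined on $L^p$ by the Cauchy integral. The \emph{angle of the $H^\infty$-calculus}
$\omega_p^H$ is the infimum of those $\theta>\omega_p$ for which
$$\|m(L)\|_{p\to p}\le C\sup_{\Sigma_\theta}|m|$$
for all such $m$. Thus $\omega_p\le\omega_p^H$. Since $L$ is accretive on $L^2$,
McIntosh's theorem gives $\omega_2^H=\omega_2$; see \cite{Mc,Haase}. Hence $m(L)$ is a
bounded operator on $L^2$ for every $m\in H^\infty(\Sigma_\theta)$ with
$\theta>\omega_2$. By convention it vanishes on the kernel of $L$.

To treat critical sectors, fix $\eta\in C_c^\infty(1/2,2)$ with
$\sum_{j\in\Z}\eta(2^{-j}\rho)=1$ for $\rho>0$. A function
$m\in H^\infty(\Sigma_\theta)$ has non-tangential limits almost everywhere on the
boundary, and its H\"ormander norm of order $J$ is
$$\|m\|_{\theta,J}=\max_\pm\sup_{t>0}
\big\|\eta(\cdot)\,m(te^{\pm i\theta}\cdot)\big\|_{H^J(\R)},$$
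where $H^J(\R)$ is the $L^2$-Sobolev space. Finally, set
$$\theta_p=\arcsin|1-2/p|.$$

Our aim is to determine $\omega_p^H$. The answer is the following theorem (Theorem
\ref{thm:mult} below gives a more precise form).

\begin{theorem}\label{main}
Assume $(A1)$ or $(A2)$, and let $1<p<\infty$.
\begin{itemize}
\item[{\rm(i)}] We have $\omega_p\le\omega_p^H\le\max\{\omega_p,\omega_2\}$.
\item[{\rm(ii)}] If $L$ is self-adjoint on $L^2$, then
$\omega_p^H=\omega_p\le\theta_p$.
\item[{\rm(iii)}] If $L$ is self-adjoint on $L^2$ and $p\ne2$, then, for all $J>1/2$,
$m\in H^\infty(\Sigma_{\theta_p})$ and $s\in\R$,
$$\|m(L)\|_{p\to p}\le C_{p,J}\|m\|_{\theta_p,J},\qquad
\|L^{is}\|_{p\to p}\le C_p(1+|s|)^{1/2}e^{\theta_p|s|}.$$
The constants do not depend on $(\M,\tau)$ or on $L$.
\end{itemize}
\end{theorem}

The subject begins with Stein's multiplier theorem \cite{Stein} and with the
transference method \cite{CRW,Cow}, which gives $\omega_p^H\le\pi/2$ under $(A1)$. For
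symmetric contraction semigroups, Cowling \cite{Cow} obtained
$\omega_p^H\le\pi|1/2-1/p|$. The better bound $\omega_p\le\theta_p$ for the angle of
sectoriality is due, in increasing generality, to Bakry \cite{Bak}, Liskevich and
Perelmuter \cite{LP}, and Kriegler \cite{Kr}. Carbonaro and Dragi\v{c}evi\'c \cite{CD}
then used a Bellman function to prove $\omega_p^H\le\theta_p$, together with the
commutative case of (iii) for $J>3/2$. The Ornstein--Uhlenbeck semigroup shows that no
smaller angle works for the whole class \cite{GMMST}; see \cite{CD2} for its
non-symmetric versions. These results do not determine $\omega_p^H$ for a semigroup
with $\omega_p<\theta_p$.

Whether the two angles agree for every operator with a bounded $H^\infty$-calculus is a
question of Cowling, Doust, McIntosh and Yagi \cite{CDMY}. Kalton \cite{Kal} found a
counterexample on a specially constructed Banach space, and Kalton, Lorist and Weis
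\cite{KLW} found one on a closed subspace of $L^p$. To our knowledge, the question has
remained open on $L^p$ itself, and also for Markov generators. Theorem \ref{main}(ii)
and Example \ref{exm1} settle both cases.

The noncommutative theory was developed by Junge, Le Merdy and Xu \cite{JLX}. They
reached Cowling's angle $\pi|1/2-1/p|$ for semigroups known to have a calculus of some
angle, for instance through a dilation. Kriegler \cite{Kr} proved
$\omega_p\le\theta_p$ for large classes of noncommutative semigroups. As far as we
know, Cowling's angle has remained the best general bound for $\omega_p^H$. The Bellman
function of \cite{CD} is defined by comparing the sizes of its two arguments at each
point, which has no direct meaning for non-commuting operators.

Our method comes from the paper of Li and Wang \cite{LW} on Littlewood--Paley--Stein
estimates for non-local Dirichlet forms. Following Dungey \cite{Dun}, they replace the
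chain rule in Stein's argument by the pseudo-gradient of a finite jumping kernel. We
use this device for the resolvent kernels $(1+tL)^{-1}$, one for each dyadic scale, and
we apply it to the weight against which a square function is tested. It shows that the
smoothed weight commutes with the resolvent up to errors that are summable over the
scales. The main term then needs only $L^2$ bounds, and the errors need only $L^p$
bounds at one scale at a time. For Euclidean Fourier multipliers, passages from one
scale to all scales were found by Carbery \cite{Car} and Seeger \cite{See} through
Calder\'on--Zygmund theory. Our last step, from square functions to multipliers,
follows the scheme of Kalton and Weis \cite{KW}; see also \cite{KrW}.

Two examples show the scope of Theorem \ref{main}. The first proves that $\omega_2$
cannot be removed from (i).

\begin{example}\label{exm1}\it
Let $0<a<1$, and let $\pi(n)=(1-a)a^n$ on $\mathbb N_0=\{0,1,\dots\}$. Put
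$$Af(n)=f(n)-af(n+1)-(1-a)f(0).$$
On the product of countably many copies of $(\mathbb N_0,\pi)$, let
$L=\sum_{k\ge1}2^{-k}A_k$, where $A_k$ is $A$ acting on the $k$-th coordinate. Then
$e^{-tL}$ is a Markov semigroup satisfying $(A1)$, and for every $2<p<\infty$,
$$\omega_p=\arcsin a^{1-1/p}<\arcsin a^{1/2}=\omega_2=\omega_p^H.$$
The adjoint semigroup satisfies $\omega_p<\omega_p^H$ for every $1<p<2$.
\end{example}

The second concerns Fourier multipliers on arbitrary discrete groups.

\begin{example}\label{exm2}\it
Let $G$ be a discrete group, and let $\psi:G\to[0,\infty)$ be symmetric and
conditionally negative definite, with $\psi(e)=0$. Let $1<p<\infty$, $p\ne2$, and let
$m\in H^\infty(\Sigma_{\theta_p})$ satisfy $\|m\|_{\theta_p,J}<\infty$ for some
$J>1/2$. Then $m\circ\psi$, with $m(0):=0$, is a completely bounded Fourier multiplier
on the $L^p$ space of the group von Neumann algebra of $G$.
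\end{example}

Section \ref{section2} contains the estimates for weights. Theorem \ref{main} and the
examples are proved in Section \ref{section3}.

\section{Littlewood--Paley--Stein estimates for weights}\label{section2}
In this section we assume $(A1)$ or $(A2)$, we fix $2<p<\infty$, and we define
$r\in(1,\infty)$ by
$$\frac1r+\frac2p=1.$$

\subsection{Pseudo-gradient}
We first explain the idea. The $L^{p/2}$ norm of $\sum_k|V_kx_k|^2$ is computed by
testing against weights $0\le w\in L^r$. If the operators $V_k$ commuted with
multiplication by $w^{1/2}$, their $L^2$ bounds would be enough. So we need to measure
how much a weight varies along the jumps of a kernel. For an operator
$Af(x)=\int(f(x)-f(y))\,J(x,dy)$ with finite jumping kernel, the pseudo-gradient of
\cite{Dun,LW} is $\Gamma_r(f)=rfAf-f^{2-r}A(f^r)$. For $f>0$ it satisfies
\begin{equation}\label{e:pseudo}
f(x)^{r-2}\Gamma_r(f)(x)=r\int F(f(y),f(x))\,J(x,dy),\qquad
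F(a,b):=\frac{a^r}r+\frac{b^r}{r'}-ab^{r-1}.
\end{equation}
We shall use the integral of this expression, which also makes sense for operators.

We associate a positive semigroup $(S_t)_{t\ge0}$ with $(P_t)_{t\ge0}$. Under $(A2)$,
let $S_t=P_t$. Under $(A1)$, let $(S_t)_{t\ge0}$ be the modulus semigroup of
\cite{Kip,Kub}. It is positive, contractive on every $L^q$, strongly continuous for
$q<\infty$, and satisfies $|P_tf|\le S_t|f|$. For $t>0$, set
$$R_t=(1+tL)^{-1}=\int_0^\infty e^{-s}P_{ts}\,ds,\qquad
Q_t=\int_0^\infty e^{-s}S_{ts}\,ds.$$
The operator $Q_t$ and its adjoint $Q_t^*$ are positive contractions on every $L^q$. By
the Cauchy--Schwarz inequality under $(A1)$, and by the Kadison--Schwarz inequality
under $(A2)$,
\begin{equation}\label{e:schwarz}
|R_tx|^2\le Q_t(|x|^2),\qquad x\in L^p.
\end{equation}

We also use the maximal ergodic theorem of Dunford and Schwartz, proved for von Neumann
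algebras by Junge and Xu \cite{JX}. It states that for $0\le w\in L^r$ there is
$0\le W\in L^r$ with $\|W\|_r\le C_r\|w\|_r$ and $t^{-1}\int_0^tS_s^*w\,ds\le W$ for
all $t>0$. Since $Q_t^*$ is an average of these means,
\begin{equation}\label{e:max}
Q_t^*w\le W,\qquad t>0.
\end{equation}

For $c\in L^2$ and $0\le w\in L^r$, define
$$D_t(c)=\re\langle c-Q_tc,c\rangle,\qquad
D_{t,r}(w)=\tau\big((w-Q_t^*w)w^{r-1}\big).$$
Both are non-negative by H\"older's inequality. The first is a non-local Dirichlet form
with finite jumping kernel. For a doubly stochastic kernel $Q_t$ on a measure space,
$rD_{t,r}(w)$ is the integral of \eqref{e:pseudo} with $A=I-Q_t^*$ and $f=w$.

For a simple $w=\sum_iw_ie_i$ with $w_i>0$ and for $\zeta\in\mathbb C$, we write
$w^\zeta=\sum_iw_i^\zeta e_i$. The next lemma is an inequality of Stroock--Varopoulos
type.

\begin{lemma}\label{lem:SV}
Let $\gamma=\min\{1/r,1/r'\}$. For every simple $w\ge0$, $t>0$ and $\sigma\in\R$,
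$$2\gamma\,D_t\big(w^{r(1+i\sigma)/2}\big)\le(1+\sigma^2)\,D_{t,r}(w).$$
\end{lemma}
\begin{proof}
Write $w=\sum_iw_ie_i$, and put
$$J_{ij}=\tau(e_iQ_te_j),\qquad \kappa_i=\tau(e_i)-\sum_jJ_{ij},\qquad
\kappa_j'=\tau(e_j)-\sum_iJ_{ij}.$$
These numbers are non-negative, because $Q_t$ is positive and contractive on $L^\infty$
and $L^1$. For $c=\sum_ic_ie_i$ with complex $c_i$, expanding the definitions gives
\begin{align*}
2D_t(c)&=\sum_{i,j}J_{ij}|c_i-c_j|^2+\sum_i(\kappa_i+\kappa_i')|c_i|^2,\\
D_{t,r}(w)&=\sum_{i,j}J_{ij}F(w_i,w_j)
+\sum_i\Big(\frac{\kappa_i}r+\frac{\kappa_i'}{r'}\Big)w_i^r.
\end{align*}
By the weighted arithmetic--geometric mean inequality,
$$\Big(\frac1r-\gamma\Big)a^r+\Big(\frac1{r'}-\gamma\Big)b^r+2\gamma(ab)^{r/2}
\ge ab^{r-1},\qquad a,b\ge0.$$
This is the refined Young inequality $F(a,b)\ge\gamma(a^{r/2}-b^{r/2})^2$ of \cite{KM}.
Hence $2\gamma D_t(w^{r/2})\le D_{t,r}(w)$. The map $s\mapsto s^{1+i\sigma}$ on
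$(0,\infty)$ preserves moduli and has Lipschitz constant $(1+\sigma^2)^{1/2}$. So the
formula for $D_t$ gives $D_t(w^{r(1+i\sigma)/2})\le(1+\sigma^2)D_t(w^{r/2})$.
\end{proof}

The following proposition corresponds to the time integration of the pseudo-gradient in
\cite[Section 2]{LW}. Here the jumping kernel changes with the scale.

\begin{proposition}\label{prop:LPS}
Let $u>0$, $t_k=2^ku$ for $k\in\Z$, $0\le w\in L^r$ and $w_k=Q_{t_k}^*w$. Then
$w_k\le2w_{k+1}$ for all $k$, and
$$\sum_{k\in\Z}D_{t_k,r}(w_{k+1})\le\frac1r\|w\|_r^r.$$
\end{proposition}
\begin{proof}
The resolvent identity reads $Q_t^*-Q_{2t}^*=(I-Q_t^*)Q_{2t}^*$. Therefore
$$w_k-w_{k+1}=w_{k+1}-Q_{t_k}^*w_{k+1}.$$
The right hand side is at most $w_{k+1}$, which proves the first assertion. By the same
identity and the inequalities of H\"older and Young,
$$D_{t_k,r}(w_{k+1})=\tau(w_kw_{k+1}^{r-1})-\|w_{k+1}\|_r^r
\le\frac1r\big(\|w_k\|_r^r-\|w_{k+1}\|_r^r\big).$$
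The sum telescopes, and $\|w_k\|_r\le\|w\|_r$ for all $k$.
\end{proof}

\subsection{Commutators with a weight: the resolvent case}
Since $1/p+1/(2r)=1/2$, right multiplication by $w^{1/2}$ maps $L^p$ to $L^2$ when
$0\le w\in L^r$. Its commutator with $R_t$ is controlled by $D_{t,r}(w)$.

\begin{proposition}\label{prop:comm}
For all $t>0$, $0\le w\in L^r$ and $x\in L^p$,
$$\big\|(R_tx)w^{1/2}-R_t(xw^{1/2})\big\|_2\le C_p\,D_{t,r}(w)^{1/(2r)}\|x\|_p.$$
\end{proposition}
\begin{proof}
Write $R=R_t$ and $Q=Q_t$. Approximating $w$ from below by step functions of $w$, and
using density in $L^p$, we may assume that $w$ and $x$ are simple and $\|x\|_p=1$.

(1) We claim that, for simple $y$ and $c$,
\begin{equation}\label{e:point}
|(Ry)c-R(yc)|^2\le\|y\|_\infty^2\big(|c|^2-c^*(Qc)-(Qc)^*c+Q(|c|^2)\big).
\end{equation}
Under $(A1)$, choose a set $\Omega$ of finite measure outside which $y$ and $c$ vanish.
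For a constant $\alpha\in\mathbb C$, \eqref{e:schwarz} and $Q1_\Omega\le1$ give
\begin{align*}
|\alpha Ry-R(yc)|^2&\le\|y\|_\infty^2\,Q\big(1_\Omega|\alpha-c|^2\big)\\
&\le\|y\|_\infty^2\big(|\alpha|^2-2\re(\bar\alpha\,Qc)+Q(|c|^2)\big).
\end{align*}
Use this on the set $\{c=\alpha\}$, for each of the finitely many values $\alpha$ of
$c$.

Under $(A2)$, Stinespring's theorem gives $Ry=V^*\varpi(y)V$ with a
$*$-representation $\varpi$ and $V^*V=R1\le1$. Then
\begin{align*}
(Ry)c-R(yc)&=V^*\varpi(y)\big(Vc-\varpi(c)V\big),\\
|Vc-\varpi(c)V|^2&=c^*(R1)c-c^*(Rc)-(Rc)^*c+R(|c|^2),
\end{align*}
and \eqref{e:point} follows because $Q=R$.

Taking traces in \eqref{e:point} and using $\tau(Q(|c|^2))\le\|c\|_2^2$, we obtain in
both cases
\begin{equation}\label{e:infty}
\|(Ry)c-R(yc)\|_2^2\le2D_t(c)\|y\|_\infty^2.
\end{equation}

(2) Let $x=v|x|$ be the polar decomposition. For $0\le\re\zeta\le1$, put
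$$x_\zeta=v|x|^{p(1-\zeta)/2},\qquad c_\zeta=w^{r\zeta/2},\qquad
G(\zeta)=\frac{(Rx_\zeta)c_\zeta-R(x_\zeta c_\zeta)}{1+\zeta}.$$
The $L^2$-valued function $G$ is bounded and holomorphic on the closed strip. If
$\re\zeta=0$, then $\|x_\zeta\|_2=1$ and $\|c_\zeta\|_\infty\le1$, so
$\|G(\zeta)\|_2\le2$. If $\re\zeta=1$, then $\|x_\zeta\|_\infty=1$, so \eqref{e:infty}
and Lemma \ref{lem:SV} give $\|G(\zeta)\|_2^2\le\gamma^{-1}D_{t,r}(w)$. By the three
lines theorem,
$$\|G(1/r)\|_2\le2^{1-1/r}\big(\gamma^{-1}D_{t,r}(w)\big)^{1/(2r)}.$$
Since $x_{1/r}=x$ and $c_{1/r}=w^{1/2}$, this is the assertion.
\end{proof}

\begin{remark}
For a doubly stochastic kernel on a measure space, Proposition \ref{prop:comm} also
follows from H\"older's inequality, Lemma \ref{lem:SV} and the bound
$|a^{1/2}-b^{1/2}|^{2r}\le|a^{r/2}-b^{r/2}|^2$. Thus a quadratic energy controls a
higher power of the increments. Nothing similar holds for gradients. This is why we use
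non-local forms even when $L$ is a differential operator.
\end{remark}

\subsection{Commutators with a weight: the complex time case}
Let $\omega_2<\theta<\pi/2$, and let $\Lambda=\overline{\Sigma_{\pi/2-\theta}}$. The
semigroup is bounded and holomorphic on $L^2$ in a sector of angle larger than
$\pi/2-\theta$, so
\begin{equation}\label{e:K2}
K_2:=\sup_{z\in\Lambda\setminus\{0\}}
\big(\|P_z\|_{2\to2}+\|(zL)^2P_z\|_{2\to2}\big)<\infty.
\end{equation}
If $L$ is self-adjoint, $K_2$ is bounded in terms of $\theta$ alone. In this subsection
we assume that, for some $K\ge1$,
\begin{equation}\label{e:K}
\|P_zx\|_p\le K\|x\|_p,\qquad z\in\Lambda,\ x\in L^2\cap L^p.
\end{equation}
Constants $C$ depend only on $p$ and $K_2$. The norm $\|\cdot\|_{p\to2}$ is computed on
$L^2\cap L^p$, and $[B,V]=BV-VB$. Put
$$\varphi(\lambda)=\frac{\lambda}{(1+\lambda)^2},\qquad\text{so that}\qquad
\varphi(tL)=R_t(I-R_t).$$

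\begin{lemma}\label{lem:duh}
For every bounded operator $B$ on $L^2$, every $t>0$ and every $z\in\Lambda$,
$$\big\|[B,\varphi(tL)^2P_z]\big\|_{p\to2}\le CK\,\big\|[B,R_t]\big\|_{p\to2}.$$
\end{lemma}
\begin{proof}
Write $R=R_t$ and $\beta=\|[B,R]\|_{p\to2}$. Since $tLR=I-R$, the function
$s\mapsto RP_{(1-s)z}BP_{sz}R$ is strongly continuously differentiable on $L^2$ for
$0\le s\le1$. Its derivative is
$$\frac zt\,P_{(1-s)z}\big((I-R)BR-RB(I-R)\big)P_{sz}
=\frac zt\,P_{(1-s)z}[B,R]P_{sz}.$$
Hence
$$R[B,P_z]R=\frac zt\int_0^1P_{(1-s)z}[B,R]P_{sz}\,ds.$$
By \eqref{e:K2} and the identity $(I-R)^2=(tL)^2R^2$,
$$\|(I-R)^2P_\zeta\|_{2\to2}\le4K_2\min\{1,t^2/|\zeta|^2\},\qquad\zeta\in\Lambda.$$
Together with \eqref{e:K}, this gives
\begin{equation}\label{e:middle}
\big\|(I-R)^2R[B,P_z]R\big\|_{p\to2}
\le4K_2K\beta\int_0^\infty\min\{1,s^{-2}\}\,ds=8K_2K\beta.
\end{equation}
Now put $Y=(I-R)^2R$, so that $\varphi(tL)^2P_z=YP_zR$ and
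$$[B,YP_zR]=[B,Y]P_zR+Y[B,P_z]R+YP_z[B,R].$$
Since $R$ is a contraction on $L^2$ and on $L^p$, the Leibniz rule gives
$\|[B,Y]\|_{p\to2}\le8\beta$. So the first term has norm at most $8K\beta$. The second
is bounded by \eqref{e:middle}, and the third by $4K_2\beta$.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm:sq}
Let $2<p<\infty$ and $\omega_2<\theta<\pi/2$, and assume \eqref{e:K}. Let $u>0$ and
$t_k=2^ku$. For complex measures $\nu_k$ on $\Lambda$ of total variation at most one,
set
$$V_k=\int_\Lambda\varphi(t_kL)^2P_z\,\nu_k(dz).$$
Then, for every finitely supported sequence $(x_k)_{k\in\Z}$ in $L^2\cap L^p$,
$$\Big\|\Big(\sum_k|R_{t_k}V_kx_k|^2\Big)^{1/2}\Big\|_p
\le CK\Big\|\Big(\sum_k|x_k|^2\Big)^{1/2}\Big\|_p.$$
\end{theorem}
\begin{proof}
Put $X=\sum_k|x_k|^2$, and let $w\ge0$ be simple with $\|w\|_r\le1$. Let
$w_k=Q_{t_k}^*w$, and take $W$ as in \eqref{e:max}. The operator
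$B_ky=yw_{k+1}^{1/2}$ is bounded on $L^2$, because $w_{k+1}\in L^\infty$. By
Propositions \ref{prop:comm} and \ref{prop:LPS}, the numbers
$\beta_k=\|[B_k,R_{t_k}]\|_{p\to2}$ satisfy
\begin{equation}\label{e:beta}
\sum_k\beta_k^{2r}\le C\sum_kD_{t_k,r}(w_{k+1})\le C.
\end{equation}
We have $\|V_k\|_{2\to2}\le4K_2$, and Lemma \ref{lem:duh} gives
$\|[B_k,V_k]\|_{p\to2}\le CK\beta_k$. Using \eqref{e:schwarz} and $w_k\le2w_{k+1}$, we
get
\begin{align*}
\tau\big(|R_{t_k}V_kx_k|^2w\big)&\le\tau\big(|V_kx_k|^2w_k\big)
\le2\|B_kV_kx_k\|_2^2\\
&\le C\|B_kx_k\|_2^2+CK^2\beta_k^2\|x_k\|_p^2.
\end{align*}
For the first term, \eqref{e:max} yields
$$\sum_k\|B_kx_k\|_2^2=\sum_k\tau(|x_k|^2w_{k+1})\le\tau(XW)\le C\|X\|_{p/2}.$$
For the second, H\"older's inequality and \eqref{e:beta} yield
$$\sum_k\beta_k^2\|x_k\|_p^2\le C\Big(\sum_k\|x_k\|_p^p\Big)^{2/p}\le C\|X\|_{p/2}.$$
The last step is the standard inequality
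$\sum_k\tau(a_k^q)\le\tau((\sum_ka_k)^q)$ for $a_k\ge0$ and $q=p/2\ge1$. Taking the
supremum over $w$ completes the proof.
\end{proof}

Assumption \eqref{e:K} was used only for the commutators, while the main term used the
$L^2$ bound. This accounts for the two angles in Theorem \ref{main}(i).

\section{Functional calculus for $1<p<\infty$}\label{section3}
We continue to assume $(A1)$ or $(A2)$. Three lemmas prepare the proof of the multiplier
theorem. Let $\mathscr R$ be the set of rational functions
$$f(\lambda)=\sum_{|k|\le n}\eps_k\varphi(2^ku\lambda),\qquad
n\ge0,\ u>0,\ \eps_k=\pm1.$$
This set is invariant under dilations. There is an absolute constant $C$ such that
$|f(\lambda)|+|\lambda f'(\lambda)|\le C$ for $f\in\mathscr R$ and $\re\lambda\ge0$.

We claim no novelty for the first lemma. Under $(A1)$ it is classical. For Markov
semigroups on finite von Neumann algebras it follows from a dilation theorem announced
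by Junge, Ricard and Shlyakhtenko. We give a proof in the same spirit that relies only
on published results.

\begin{lemma}\label{lem:unc}
For $1<p<\infty$ and $f\in\mathscr R$, we have $\|f(L)\|_{p\to p}\le C_p$.
\end{lemma}
\begin{proof}
Let $L_h=(I-R_h)/h$. Then $(1+tL_h)^{-1}=(h+tR_{t+h})/(t+h)$, so $f(L_h)\to f(L)$ in
norm as $h\to0$. By dilation invariance, it suffices to prove
\begin{equation}\label{e:disc}
\|f(I-T)\|_{p\to p}\le C_p,\qquad f\in\mathscr R,\quad T=R_h.
\end{equation}
The function $\tilde f(z)=f(1-z)$ is holomorphic near the closed unit disc, and
$$|\tilde f(e^{is})|+\Big|s\frac d{ds}\tilde f(e^{is})\Big|\le C,\qquad|s|\le\pi.$$
Every noncommutative $L^p$ space $X$ is a UMD space, with a constant depending only on
$p$; see \cite{PX}. By the vector-valued Marcinkiewicz theorem \cite{Bou,BG},
$\tilde f$ is therefore a Fourier multiplier on $\ell^p(\Z;X)$ of norm at most $C_p$.
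By transference \cite{CW,BG},
\begin{equation}\label{e:transf}
\|\tilde f(U)\|\le C_p\quad\text{for every invertible isometry $U$ of $X$.}
\end{equation}

Under $(A1)$, $T$ is dominated by the positive contraction $Q_h$ of $L^p$. For such
operators, $\|\tilde f(T)\|_{p\to p}$ is at most the multiplier norm of $\tilde f$ on
$\ell^p(\Z)$, by \cite{CRW}. This proves \eqref{e:disc}.

Assume $(A2)$, and suppose first that $\tau$ is finite. The map $T$ is normal and
completely positive, and $\tau((Tx)y)=\tau(x(Ty))$. For such a map, Shlyakhtenko
\cite{Shl} constructs a finite von Neumann algebra $\N\supset\M$, with a trace
extending $\tau$ and trace-preserving conditional expectation $E:\N\to\M$, and a
self-adjoint $\xi\in\N$ such that
$$E\xi=0,\qquad E(\xi x\xi)=Tx,\quad x\in\M.$$
Tensoring $\N$ with $L^\infty(\{\pm1\}^2)$, we add two independent central signs
$\sigma_1,\sigma_2$. Put $\xi_j=\xi+\sigma_j(1-T1)^{1/2}$. Then $E\xi_j=0$,
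$E(\xi_j^2)=1$ and $E(\xi_1x\xi_2)=Tx$. For $\delta>0$, let
$$a=e^{i\delta\xi_1},\qquad b=e^{-i\delta\xi_2},\qquad \Phi_\delta x=E(axb).$$
Expanding the exponentials, we find that, in the operator norm on $L^p$,
\begin{equation}\label{e:Phi}
\Phi_\delta=I-\delta^2(I-T)+O(\delta^3).
\end{equation}

Let $\widetilde\N$ be the free product of copies $\N_j$, $j\in\Z$, of $\N$, amalgamated
over $\M$; see \cite{VDN}. We still write $E$ for the expectation onto $\M$. Let
$\alpha$ be the trace-preserving automorphism that shifts $\N_j$ to $\N_{j+1}$ and
fixes $\M$, and let $a_j,b_j\in\N_j$ be the copies of $a,b$. Then
$Uy=a_0\alpha(y)b_0$ is an invertible isometry of $L^p(\widetilde\N)$, and
$$U^nx=a_0\cdots a_{n-1}\,x\,b_{n-1}\cdots b_0,\qquad x\in\M,\ n\ge1.$$
By freeness, the expectation onto the algebra generated by the $\N_j$ with $j\ne n-1$
agrees with $E$ on $\N_{n-1}$. Hence $EU^nx=EU^{n-1}\Phi_\delta x$, and so
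$EU^nx=\Phi_\delta^nx$. By \eqref{e:transf}, $\|f(I-\Phi_\delta)\|_{p\to p}\le C_p$ for
all $f\in\mathscr R$. We apply this to $f(\delta^{-2}\cdot)$ and let $\delta\to0$. In
view of \eqref{e:Phi}, this gives \eqref{e:disc}.

For a general trace, let $e$ run through a net of projections of finite trace
increasing to $1$, and put $\Pi_ex=exe$. The finite case applies to $\Pi_eT\Pi_e$ on
$e\M e$. These self-adjoint contractions converge strongly to $T$ on $L^2$, so
$f(I-\Pi_eT\Pi_e)\Pi_e\to f(I-T)$ strongly on $L^2$. Testing on elements of
$L^1\cap L^\infty$, we obtain \eqref{e:disc}.
\end{proof}

For $h\in L^1(\R)$, let $\hat h(s)=\frac1{2\pi}\int h(\rho)e^{-i\rho s}\,d\rho$ and
$\|h\|_{\mathcal A}=\int|\hat h(s)|\,ds$. This norm is submultiplicative and invariant
under dilations. By the Cauchy--Schwarz inequality and Plancherel's theorem,
\begin{equation}\label{e:bern}
\|h\|_{\mathcal A}\le C_J\|h\|_{H^J(\R)}\quad(J>1/2),\qquad
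\|h\|_{\mathcal A}\le C\|h\|_{L^2(\R)}^{1/2}\|h'\|_{L^2(\R)}^{1/2}.
\end{equation}
For $m\in H^\infty(\Sigma_\theta)$, define
$$N_\theta(m)=\max_\pm\sup_{t>0}
\big\|\eta(\cdot)\,m(te^{\pm i\theta}\cdot)\big\|_{\mathcal A}.$$

\begin{lemma}\label{lem:lap}
Let $0<\theta<\pi/2$ and $m\in H^\infty(\Sigma_\theta)$ with $N_\theta(m)<\infty$. For
every $t>0$ there is a complex measure $\nu$ on the boundary of
$\Sigma_{\pi/2-\theta}$, of total variation at most $C_0N_\theta(m)$, such that
$$\varphi(t\lambda)^2m(\lambda)=\int e^{-z\lambda}\,\nu(dz),\qquad
\lambda\in\Sigma_\theta.$$
The constant $C_0$ depends only on $\eta$.
\end{lemma}
\begin{proof}
By a dilation we may take $t=1$. Put $g=\varphi^2m$ and $\phi=\pi/2-\theta$. Let
$g_\pm(\rho)=g(\rho e^{\pm i\theta})$ for $\rho>0$, and $g_\pm(\rho)=0$ for $\rho\le0$.
These functions are integrable. Cauchy's formula on smaller sectors and dominated
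convergence give, for $\lambda\in\Sigma_\theta$,
$$g(\lambda)=\sum_\pm\frac{\pm e^{\pm i\theta}}{2\pi i}
\int_0^\infty\frac{g_\pm(\rho)}{\lambda-\rho e^{\pm i\theta}}\,d\rho
=\sum_\pm\frac1{2\pi}\int_0^\infty
\frac{g_\pm(\rho)}{e^{\pm i\phi}\lambda\mp i\rho}\,d\rho.$$
Since $\re(e^{\pm i\phi}\lambda)>0$, Fubini's theorem turns this into
$$g(\lambda)=\sum_\pm\int_0^\infty\exp(-se^{\pm i\phi}\lambda)\,
\hat g_\pm(\mp s)\,ds.$$
It remains to bound $\|g_\pm\|_{\mathcal A}$. Choose
$\tilde\eta\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/2,2]$. By \eqref{e:bern}, the
function $\tilde\eta(\cdot)\varphi(2^je^{\pm i\theta}\cdot)^2$ has $\mathcal A$-norm at
most $C4^{-|j|}$. Therefore
\[
\|g_\pm\|_{\mathcal A}\le\sum_{j\in\Z}\|\eta(\cdot)g_\pm(2^j\cdot)\|_{\mathcal A}
\le C\sum_{j\in\Z}4^{-|j|}N_\theta(m).\qedhere
\]
\end{proof}

The third lemma is known under $(A1)$; see \cite{Kr,HKV}. Many noncommutative cases are
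also in \cite{Kr}. We reduce the general case to the commutative one.

\begin{lemma}\label{lem:contr}
If $L$ is self-adjoint and $1<p<\infty$, then $\|P_z\|_{p\to p}\le1$ for
$|\arg z|\le\pi/2-\theta_p$.
\end{lemma}
\begin{proof}
Assume $(A2)$, fix such a $z$, and let $T=R_h$. Write a simple element as
$x=v|x|=\sum_ia_iv_i$, where $|x|=\sum_ia_ie_i$ and $v_i=ve_i$. Put
$\mu_i=\tau(e_i)$ and $c_{ij}=\langle Tv_j,v_i\rangle$, so that
$c_{ji}=\overline{c_{ij}}$. For complex numbers $\alpha_j$ of modulus one,
$$\Big|\sum_jc_{ij}\alpha_j\Big|
\le\Big\|T\Big(\sum_j\alpha_jv_j\Big)\Big\|_\infty\|v_i\|_1\le\mu_i.$$
Hence the matrix $T_0=(c_{ij}/\mu_i)$ is self-adjoint on $\ell^2(\mu)$ and contractive
on $\ell^\infty$ and $\ell^1(\mu)$. By the commutative case, $e^{-sz(I-T_0)}$ is a
contraction on $\ell^p(\mu)$ for all $s\ge0$. Differentiating at $s=0$, we get
$$\re\big(z\langle x-Tx,v|x|^{p-1}\rangle\big)
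=\re\Big(z\sum_i\mu_i(a-T_0a)_i\,a_i^{p-1}\Big)\ge0.$$
Approximating $|x|$ by step functions of $|x|$, we see that the left hand side is
non-negative for all $x\in L^p$. The Lumer--Phillips theorem now shows that
$e^{-zL_h}$ is a contraction on $L^p$, where $L_h=(I-R_h)/h$. Finally,
$e^{-zL_h}\to P_z$ strongly on $L^2$ as $h\to0$, and the bound passes to the limit by
testing on $L^1\cap L^\infty$.
\end{proof}

We now come to the main result of this section.

\begin{theorem}\label{thm:mult}
Assume $(A1)$ or $(A2)$. Let $1<p<\infty$, $p\ne2$, and $\omega_2<\theta<\pi/2$.
Suppose that $\|P_z\|_{p\to p}\le K$ for $|\arg z|\le\pi/2-\theta$. Then
$$\|m(L)\|_{p\to p}\le CK\,N_\theta(m),\qquad m\in H^\infty(\Sigma_\theta),$$
where $C$ depends only on $p$ and on the constant $K_2$ in \eqref{e:K2}.
\end{theorem}
\begin{proof}
The adjoint semigroup satisfies the same assumptions with $p'$ in place of $p$. Also,
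$m(L)^*=\tilde m(L^*)$ with $\tilde m(\lambda)=\overline{m(\bar\lambda)}$, and
$N_\theta(\tilde m)\le CN_\theta(m)$. So we may assume that $p>2$. We normalize $m$ so
that $C_0N_\theta(m)\le1$.

Let $\Psi(\lambda)=c\,\varphi(\lambda)^6/(1+\lambda)$, where $c>0$ is chosen so that
$\int_0^\infty\Psi(t)\,dt/t=1$. The functions
$$\Psi_n(\lambda)=\int_{2^{-n}}^{2^{n+1}}\Psi(t\lambda)\,\frac{dt}t
=\int_1^2\sum_{|k|\le n}\Psi(2^ku\lambda)\,\frac{du}u$$
converge boundedly to $1$ on $\Sigma_\theta$. By the convergence lemma
\cite{Mc,Haase}, $\Psi_n(L)m(L)\to m(L)$ strongly on $L^2$. It is therefore enough to
prove that, with $t_k=2^ku$,
\begin{equation}\label{e:goal}
\Big|\sum_{|k|\le n}\langle\Psi(t_kL)m(L)x,y\rangle\Big|\le CK\|x\|_p\|y\|_{p'}
\end{equation}
for all $n$, all $u$ and all $x,y\in L^1\cap L^\infty$.

Let $\nu_k$ be the measure of Lemma \ref{lem:lap} for $t=t_k$. We multiply the identity
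of that lemma by $\varphi(t_k\lambda)^2$ and use Fubini's theorem in the Cauchy
integral on $L^2$. This gives
$$V_k:=\varphi(t_kL)^4m(L)=\int\varphi(t_kL)^2P_z\,\nu_k(dz),$$
so Theorem \ref{thm:sq} applies to $(V_k)$. Put $x_k=\varphi(t_kL)x$ and
$y_k=\varphi(t_kL)^*y$ for $|k|\le n$. With independent random signs $\eps_k$, the sum
in \eqref{e:goal} equals
\begin{equation}\label{e:rand}
c\sum_k\langle R_{t_k}V_kx_k,y_k\rangle
=c\,\Ee\Big\langle\sum_k\eps_kR_{t_k}V_kx_k,\sum_k\eps_ky_k\Big\rangle.
\end{equation}
By Lemma \ref{lem:unc} and duality, for every choice of signs,
\begin{equation}\label{e:signs}
\Big\|\sum_k\eps_kx_k\Big\|_p\le C_p\|x\|_p,\qquad
\Big\|\sum_k\eps_ky_k\Big\|_{p'}\le C_p\|y\|_{p'}.
\end{equation}

For $p\ge2$, the noncommutative Khintchine inequality \cite{LPP,PX} states that
$(\Ee\|\sum_k\eps_ka_k\|_p^2)^{1/2}$ is comparable, with constants depending only on
$p$, to
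$$\max\Big\{\Big\|\Big(\sum_k|a_k|^2\Big)^{1/2}\Big\|_p,\
\Big\|\Big(\sum_k|a_k^*|^2\Big)^{1/2}\Big\|_p\Big\}.$$
For $a_k=R_{t_k}V_kx_k$, Theorem \ref{thm:sq} bounds the first expression. Under $(A1)$
the two expressions coincide. Under $(A2)$ we have $(P_zx)^*=P_{\bar z}(x^*)$. Hence
$a_k^*=R_{t_k}\widetilde V_k(x_k^*)$, where $\widetilde V_k$ has the same form as
$V_k$, and Theorem \ref{thm:sq} bounds the second expression as well. Consequently,
$$\Big(\Ee\Big\|\sum_k\eps_kR_{t_k}V_kx_k\Big\|_p^2\Big)^{1/2}
\le CK\Big(\Ee\Big\|\sum_k\eps_kx_k\Big\|_p^2\Big)^{1/2}.$$
Together with \eqref{e:rand} and \eqref{e:signs}, this proves \eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main}$]
If $L$ is self-adjoint, then $\omega_2=0$, and Lemma \ref{lem:contr} gives
$\omega_p\le\theta_p<\pi/2$. So (ii) follows from (i).

In (i), the case $p=2$ is McIntosh's theorem, so let $p\ne2$. If
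$\max\{\omega_p,\omega_2\}=\pi/2$, then we are in case $(A1)$, and the assertion is the
classical bound $\omega_p^H\le\pi/2$. Otherwise, take
$\max\{\omega_p,\omega_2\}<\theta<\theta'<\pi/2$. The semigroup is bounded on $L^p$ for
$|\arg z|\le\pi/2-\theta$. By analytic continuation, its versions on $L^p$ and $L^2$
agree there, and so do the resolvents outside $\overline{\Sigma_\theta}$. For
$m\in H^\infty(\Sigma_{\theta'})$, Cauchy's estimates and \eqref{e:bern} give
$N_\theta(m)\le C\sup_{\Sigma_{\theta'}}|m|$. Theorem \ref{thm:mult} now yields
$\omega_p^H\le\theta'$, which proves (i).

For (iii), Lemma \ref{lem:contr} allows us to apply Theorem \ref{thm:mult} with
$\theta=\theta_p$ and $K=1$. Here $K_2$ is bounded in terms of $p$. By \eqref{e:bern},
we have $N_\theta(m)\le C_J\|m\|_{\theta,J}$ for $J>1/2$, and
$N_\theta(m)\le C(1+|s|)^{1/2}e^{\theta|s|}$ for $m(\lambda)=\lambda^{is}$.
\end{proof}

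\begin{remark}
We do not claim that the order $1/2$ in Theorem \ref{main}(iii) is optimal. On
noncommutative algebras, our proof uses complete positivity in Proposition
\ref{prop:comm} and Lemma \ref{lem:unc}, and it uses symmetry in Lemmas \ref{lem:unc}
and \ref{lem:contr}. Semigroups without these properties are not covered.
\end{remark}

It remains to verify the two examples.

\begin{proof}[Proof of Example $\ref{exm1}$]
The operator $T=I-A$ is Markov and preserves $\pi$. So $L=I-\sum_k2^{-k}T_k$ is
bounded, and $e^{-tL}$ is a Markov semigroup satisfying $(A1)$.

(1) Let $1<p<\infty$ and $\rho=a^{1-1/p}$. We show that $\omega_p=\arcsin\rho$. On
$L^p(\pi)$, let $Ef=\int f\,d\pi$ and $Sf(n)=f(n+1)$, so that $\|S\|\le a^{-1/p}$. The
function $T^nf-a^nS^nf$ is constant, and $T$ commutes with $E$. Hence
\begin{equation}\label{e:shift}
T^n(I-E)=a^n(I-E)S^n,\qquad \|T^n(I-E)\|_{p\to p}\le2\rho^n.
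\end{equation}
Let $\arcsin\rho<\theta<\pi/2$ and $\delta=\sin\theta-\rho$. For
$|\arg z|\le\pi/2-\theta$, the identity $e^{-zA}=E+e^{-z}e^{zT}(I-E)$ and the bound
$\|A\|\le2$ give
$$\|e^{-zA}\|_{p\to p}\le\min\{1+2e^{-\delta|z|},\,e^{2|z|}\}.$$
Since $P_z$ is the product of the operators $e^{-2^{-k}zA_k}$,
$$\log\|P_z\|_{p\to p}\le\sum_{k:\,2^{-k}|z|\le1}2^{1-k}|z|
+\sum_{k:\,2^{-k}|z|>1}2e^{-\delta2^{-k}|z|}\le C_\delta.$$
Thus $\omega_p\le\arcsin\rho$.

Conversely, let $0<|\zeta|<a^{-1/p}$ with $\zeta\ne1$, and let $h_\zeta$ be the
function $n\mapsto\zeta^n$ minus its mean. It is a non-zero element of $L^p(\pi)$, and
$Ah_\zeta=(1-a\zeta)h_\zeta$ by \eqref{e:shift}. So $(1-a\zeta)/2$ is an eigenvalue of
$L$ on $L^p$. The supremum of the arguments of these eigenvalues is $\arcsin\rho$.

(2) Let $p>2$. Theorem \ref{main}(i) gives $\omega_p^H\le\omega_2=\arcsin a^{1/2}$.
Suppose that the calculus on $L^p$ is bounded on $\Sigma_\theta$ for some
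$\theta\in(\omega_p,\omega_2)$. Choose $\zeta$ with $|\zeta|<a^{-1/2}$ such that
$\lambda_0=1-a\zeta$ has argument larger than $\theta$, and put
$$g(\lambda)=\frac{\lambda}{(1+\lambda)(\lambda_0-\lambda)},\qquad
m_\eps(\lambda)=\sum_{k=1}^n\eps_kg(2^k\lambda).$$
The functions $m_\eps$ are bounded on $\Sigma_\theta$, uniformly in $n$ and in the
signs $\eps_k$. Hence $\|m_\eps(L)\|_{p\to p}\le C$.

Take $h\in L^p(\pi)$ of mean zero, and let $f=(1+A)(\lambda_0-A)h$. Denote by $f_k$ and
$(Ah)_k$ the functions $f$ and $Ah$ evaluated at the $k$-th coordinate. The operator
$2^kL$ acts as $A$ on functions of that coordinate, so $g(2^kL)f_k=(Ah)_k$. Averaging
over the signs gives
$$\sum_{k=1}^n(Ah)_k=\Ee\Big[m_\eps(L)\sum_{k=1}^n\eps_kf_k\Big].$$
For fixed signs, the functions $\eps_kf_k$ are independent with mean zero, and so are
the $(Ah)_k$. By Rosenthal's inequality \cite{Ros},
$$n^{1/2}\|Ah\|_2\le\Big\|\sum_{k=1}^n(Ah)_k\Big\|_p
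\le C\big(n^{1/2}\|f\|_2+n^{1/p}\|f\|_p\big).$$
Letting $n\to\infty$, we obtain
$$\|Ah\|_2\le C\|(1+A)(\lambda_0-A)h\|_2,$$
with $C$ independent of $h$. By density, this holds for every $h\in L^2(\pi)$ of mean
zero. For $h=h_\zeta$, the right hand side vanishes and the left hand side does not.
This contradiction shows that $\omega_p^H=\omega_2$. The assertion about the adjoint
follows by duality.
\end{proof}

\begin{proof}[Proof of Example $\ref{exm2}$]
By Schoenberg's theorem, $e^{-t\psi}$ is positive definite for every $t>0$. Hence the
Fourier multipliers $P_t$ with these symbols satisfy $(A2)$, and so do their tensor
products with the identity map of any matrix algebra. The operator $m(L)$ is the
Fourier multiplier with symbol $m\circ\psi$. The constants in Theorem \ref{main}(iii)
do not depend on the algebra, so $m(L)$ is completely bounded on $L^p$.
\end{proof}

\end{document}
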